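\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cd}{cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{exmp}[thm]{Example}
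\newtheorem{rem}[thm]{Remark}

\title[Brill--Noether theory of ample curves on surfaces]{On the Brill--Noether theory of sufficiently ample curves on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Brill--Noether theorem for a general curve $C\in|mH|$ on any polarized surface $(S,H)$, for linear series of fixed dimension $r$ and $m\gg0$. The locus $W^r_d(C)$ is irreducible and normal of the expected dimension as long as $g-d$ stays below an explicit threshold, which is linear in $m$ and sharp up to an additive constant. In every degree, we compute $\dim W^r_d(C)$ up to a constant independent of $m$, by a formula parallel to the one for general curves of fixed gonality. No condition is imposed on the canonical class or the irregularity of $S$. Both results follow from a Gieseker--Petri theorem for families of line bundles of codimension $O(m)$.
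\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, and denote by $W^r_d(C)\subset\Pic^d(C)$ the scheme of line bundles with at least $r+1$ independent sections. When $C$ has general moduli and $d\le g+r$, this scheme has dimension
$$\rho(g,r,d)=g-(r+1)(g-d+r)$$
by Griffiths--Harris \cite{GH80}. It is smooth away from $W^{r+1}_d(C)$ by Gieseker \cite{Gie82}, and irreducible for $\rho>0$ by Fulton--Lazarsfeld \cite{FL81}. A curve moving in a large linear system on a surface is usually very special in moduli, and these theorems do not apply to it.

\begin{question}\label{quest}
Let $S$ be a smooth projective surface, and let $C$ be a general member of a sufficiently ample linear system on $S$. What is the dimension of $W^r_d(C)$, and when does the Brill--Noether theorem hold for it?
\end{question}

This problem has been studied for one class of surfaces at a time. Lazarsfeld \cite{Laz86} proved the Gieseker--Petri theorem for a general curve generating the Picard group of a K3 surface; see \cite{Par95}, \cite{AF11} and \cite{Bay18} for later developments. Primitive classes on general abelian surfaces are treated in \cite{KLM19} and \cite{BL17}. Larson--Vemulapalli \cite{LV24} solved the problem for the plane and for Hirzebruch surfaces. For regular surfaces with positivity conditions on $-K_S|_C$, dimension bounds were obtained by Lelli-Chiesa \cite{LC13} and Geiger--Kretschmer \cite{GK26}. On an arbitrary surface, pencils of small degree are known to come from $S$ \cite{Ser87}\cite{Pao95}. Apart from these, to our knowledge, there was no general answer when $K_S$ is positive, even for surfaces in $\bP^3$. The difficulty is that the usual deformation argument with Lazarsfeld--Mukai bundles meets an obstruction space whose dimension grows like $K_S\cdot C$.

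We answer Question \ref{quest} for every surface, when $r$ is fixed and the linear system is a large multiple of an ample divisor $H$. Put
$$\gamma_\ell:=\min\{N\cdot H\ |\ N\in\Pic(S),\ h^0(N)\ge\ell+1\},\qquad \tau_r:=\min_{1\le\ell\le r}\frac{\gamma_\ell}{\ell}.$$
Thus $\gamma_0=0$ and $\tau_r>0$. Our first theorem determines, up to a constant, the range in which the Brill--Noether theorem holds.

\begin{thm}\label{mt:exact}
Let $(S,H)$ be any polarized surface and let $r\ge1$. There are constants $b$ and $m_0$ such that the following holds for $m\ge m_0$, a general curve $C\in|mH|$ of genus $g$, and $\gamma_rm\le d\le g+r$.
\begin{enumerate}
\item If $g-d\le\tau_rm-b$, then $W^r_d(C)$ is irreducible and normal of dimension $\rho(g,r,d)$.
\item If $g-d\ge\tau_rm+b$, then $\dim W^r_d(C)>\rho(g,r,d)$.
\end{enumerate}
\end{thm}

Beyond the threshold we determine the dimension up to a bounded error.

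\begin{thm}\label{mt:formula}
Let $(S,H)$ be any polarized surface and let $r\ge1$. There are constants $b$ and $m_0$ such that for $m\ge m_0$, a general curve $C\in|mH|$ of genus $g$, and $\gamma_rm\le d\le g+r$,
$$\Big|\dim W^r_d(C)-\max_{0\le\ell\le r}\big\{\rho(g,r-\ell,d)-\gamma_\ell m\big\}\Big|\le b.$$
Moreover, $W^r_d(C)$ is empty for $d<\gamma_rm-b$.
\end{thm}

For a general $k$-gonal curve, Pflueger \cite{Pfl17} and Jensen--Ranganathan \cite{JR21} showed that $\dim W^r_d$ is a maximum of terms $\rho(g,r-\ell,d)-\ell k$. Theorem \ref{mt:formula} has the same shape, with $\ell k$ replaced by $\gamma_\ell m$. Up to a constant, the latter is the least degree of a $g^\ell_d$ on $C$.

The main point is the following Gieseker--Petri theorem. In families of small codimension, the Petri map can fail to be injective only for a reason visible on the surface.

\begin{thm}\label{mt:petri}
Fix $(S,H)$, $r$ and $\sigma>0$. There are constants $e$ and $m_0$ with the following property. Let $m\ge m_0$, let $C\in|mH|$ be very general, and let $|g-d|\le\sigma m$. Let $A$ be a very general point of an irreducible subvariety of $\Pic^d(C)$ of codimension at most $\sigma m$, and let $s_0,\dots,s_r$ be a basis of a subspace $V\subset H^0(A)$. Then either
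$$V\otimes H^0(\omega_C\otimes A^{-1})\lra H^0(\omega_C)$$
is injective, or $\sum f_is_i=0$ for some $f_i\in H^0(\cO_S(eH))$, not all zero.
\end{thm}

The proof has two stages. We first bound the kernel of the Petri map by $cm$, for a constant $c$ which does not depend on $\sigma$. This uses the kernel bundles of \cite{Laz86} and the generic smoothness argument of \cite{Par95}, \cite{AF11}. We then impose base points, as in Fulton--Harris--Lazarsfeld \cite{FHL84}. If there is a Petri relation, it remembers where the base points are, so each base point produces one more parameter than expected. Imposing many more than $cm$ of them gives a contradiction. The plan of combining a rough bound with repeated degeneration is that of Gieseker--Li \cite{GL96} and O'Grady \cite{OG96} for moduli of vector bundles. In our situation the sections can acquire relations on $S$ in the limit. We therefore replace $V\otimes\cO_S$ by an arbitrary sheaf in a bounded family, and control its instability by an induction on the rank (Proposition \ref{pro:mixed}).

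Section \ref{sec:pre} sets up the notation. Section \ref{sec:linear} contains the estimates with error linear in $m$, and Section \ref{sec:petri} removes this error. The dimensions of the Brill--Noether loci are computed in Section \ref{sec:dim}.

\subsection*{Conventions}
We work over $\bC$. The surface $S$ is smooth, connected and projective, $H$ is ample, and $L:=\cO_S(mH)$. We write $P(a)=P\otimes\cO_S(aH)$ and $\mu(P)=c_1(P)\cdot H/\rk P$. Semistability and Harder--Narasimhan (HN) filtrations refer to this slope.

A \emph{bounded sheaf} is a torsion free sheaf on $S$ in a bounded family chosen before $m$. The implied constants in $O(1)$ and $O(m)$ are also chosen before $m$. In a conclusion, these families and constants may depend on the families and constants in the hypotheses, and each statement is asserted for $m$ large in terms of the same data.

In contrast, \emph{the letter $c$ denotes a positive constant depending only on $(S,H)$ and on a fixed integer $n$}, which bounds the ranks of the sheaves in the statement. It may grow from line to line. Thus a term $O(1)$ can be absorbed into $cm$, whereas a term $O(m)$ cannot.

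\section{Preliminaries}\label{sec:pre}

\subsection{Slopes and sections}
Duals, HN subsheaves and HN factors of bounded sheaves are bounded. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL10}, so are their torsion free quotients of slope at most $O(1)$.

Let $P$ be torsion free of rank $k\le n$, with HN slopes $\mu_1\ge\dots\ge\mu_k$ repeated according to rank. The Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL10}, applied to each HN factor, gives
\begin{equation}\label{eq:lps}
2H^2\cdot h^0(P)\le\sum_{l=1}^k\max\{0,\mu_l+c\}^2.
\end{equation}
Tensor products of semistable sheaves are semistable modulo torsion \cite[Theorem 3.1.4]{HL10}. Hence, for torsion free sheaves $P$ and $Q$,
\begin{equation}\label{eq:hom}
\hom(P,Q)\text{ is bounded in terms of the ranks and of }\mu_{\max}(Q)-\mu_{\min}(P),
\end{equation}
by a nondecreasing function of these numbers.

\subsection{Counting parameters}
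Fix a countable algebraically closed field $\Bbbk_0\subset\bC$ over which $(S,H)$ is defined. From now on, \emph{$C\in|L|$ is generic over $\Bbbk_0$}, and $\Bbbk_1$ is the algebraic closure of its field of definition over $\Bbbk_0$. Both $g$ and $\dim|L|$ are equal to $L^2/2+O(m)$.

Let $x$ be a finite collection of sheaves, morphisms and divisors, considered up to isomorphism. Let $\delta(x)$ be the least transcendence degree over $\Bbbk_1$ of an algebraically closed field over which $x$ is defined. Define $\delta_0(x)$ in the same way over $\Bbbk_0$. A bounded sheaf has $\delta_0=O(1)$. For $A\in\Pic^d(C)$, the number $\delta(A)$ is the dimension of the smallest $\Bbbk_1$-subvariety containing $A$. We set
$$\cd(A):=g-\delta(A).$$

\begin{defn}
A line bundle $A$ on $C$ is \emph{admissible} if $|\deg A-g|=O(m)$ and $\cd(A)=O(m)$.
\end{defn}

We always write $B=\omega_C\otimes A^{-1}$, and similarly $B'$, $B_0$ for $A'$, $A_0$. If $A$ is admissible, then so are $B$ and $L\otimes A^{-1}$. Twisting by $\pm D$, for an effective divisor $D$, changes $\cd$ by at most $\deg D$.

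\subsection{Petri maps}\label{subsec:maps}
Let $P$ be bounded of rank $k$, and let $P_C$ be the vector bundle $(P|_C)/\text{torsion}$. Define
$$\eps(P,A):=g-1-\deg A+m\,\mu(P).$$
Then $\eps(P^\vee,B)=-\eps(P,A)$. By Riemann--Roch and Serre duality,
\begin{equation}\label{eq:rr}
h^0(P_C\otimes B)=\hom(P,A)+k\,\eps(P,A)+O(1).
\end{equation}
For $P=0$, the product $k\,\eps(P,A)$ is understood to be zero.

A nonzero morphism $s:P\to A$ has a Petri map
$$\mu_s:H^0(P_C\otimes B)\lra H^0(\omega_C).$$
Its kernel is $H^0(\cK_s\otimes B)$, where $\cK_s:=\ker(P_C\to A)$.

\begin{defn}
A morphism $s:P\to A$ is \emph{nondegenerate} if it is nonzero and its kernel, as a sheaf on $S$, is semistable.
\end{defn}

The kernel of any nonzero $s$ has rank $k$ and slope $\mu(P)-mH^2/k$.

\begin{rem}\label{rem:free}
The quotient $P^{\vee\vee}/P$ has length $O(1)$. So $s$ extends to a morphism $P^{\vee\vee}\to A(D)$ for an effective divisor $D$ of degree $O(1)$, and the two kernels agree outside a finite set. In the estimates below we may therefore assume that $P$ is locally free. For the same reason, $P\mapsto P_C$ preserves short exact sequences of bounded sheaves, up to homology of length $O(1)$.
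\end{rem}

\section{Estimates with linear error}\label{sec:linear}

\subsection{First order deformations}

\begin{lem}\label{lem:conormal}
If $P$ is bounded and $s:P\to A$ is nonzero, then $\cd(A)\ge\rk\mu_s-O(1)$. The error term can be omitted if $P$ is defined over $\Bbbk_1$.
\end{lem}
\begin{proof}
Let $\Bbbk_2\supset\Bbbk_1$ be an algebraically closed field of definition of $P$, of transcendence degree $\delta(P)$. Let $X$ be the $\Bbbk_2$-closure of $A$ in $\Pic(C)$, so that $\dim X\ge\delta(A)-\delta(P)$. Spread $(A,s)$ out over a $\Bbbk_2$-variety dominating $X$. By generic smoothness, $s$ extends to first order along every $\eta\in T_AX\subset H^1(\cO_C)$. Thus $\eta\cup s=0$ in $H^1(P_C^\vee\otimes A)$, which means that $\eta$ annihilates the image of $\mu_s$.
\end{proof}

If $A$ is admissible, then $A(a)$ has a nonzero section for some $a=O(1)$, and the lemma gives $h^1(A(a))=O(m)$. Every bounded sheaf is a quotient of $\cO_S(-aH)^{\oplus O(1)}$ for such an $a$. Therefore
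\begin{equation}\label{eq:rough}
\hom(P,A)=O(m)\quad\text{for $P$ bounded and $A$ admissible.}
\end{equation}

Fix an effective divisor $\Gamma\ne0$ with $|\Gamma-K_S|\ne\emptyset$, and put $c_0:=\Gamma\cdot H\ge1$.

\begin{lem}\label{lem:sard}
Let $P$ be bounded of any rank $k$, and let $s:P\to A$ be nondegenerate. Then
\begin{align}
\dim\ker\mu_s&\le\hom(P,A)+kc_0m+O(1),\label{eq:sard}\\
\cd(A)&\ge k\big(\eps(P,A)-c_0m\big)-O(1).\label{eq:crude}
\end{align}
\end{lem}
\begin{proof}
The second inequality follows from the first, (\ref{eq:rr}) and Lemma \ref{lem:conormal}. For the first, assume that $P$ is locally free. We may also assume that $s$ is surjective, since replacing $A$ by the image enlarges $\ker\mu_s$ and shrinks $\Hom(P,A)$. Then $F:=\ker s$ is locally free, and $F|_C$ is an extension of $\cK_s$ by $A\otimes L^{-1}$. This gives an exact sequence
$$\Hom(F,A)\stackrel{\alpha}\lra H^0(L|_C)\lra H^1(\cK_s^\vee\otimes A)\lra\Ext^1_S(F,A),$$
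whose third term is dual to $\ker\mu_s$.

The map $\alpha$ is the differential at $[s]$ of the support morphism on the Quot scheme of $P$. Over a field of definition of $P$ of transcendence degree $O(1)$ over $\Bbbk_0$, the point $C\in|L|$ has transcendence degree at least $\dim|L|-O(1)$. Applying generic smoothness to the closure of $[s]$ over this field, we get $\rk\alpha\ge\dim|L|-O(1)$. Since $h^0(L|_C)\le\dim|L|+h^1(\cO_S)$, it follows that
$$\dim\ker\mu_s\le\ext^1(F,A)+O(1)\le\ext^1(F,P)+\ext^2(F,F)+O(1).$$
As $F$ is semistable, $\ext^2(F,F)=\hom(F,F\otimes\omega_S)=O(1)$ by (\ref{eq:hom}). By Serre duality,
$$\ext^1(F,P)=\ext^1(P,F\otimes\omega_S)\le\hom(P,A\otimes\omega_S)+\ext^1(P,P\otimes\omega_S).$$
The last term is $O(1)$. Finally $A\otimes\omega_S\subset A(\Gamma)$, so $\hom(P,A\otimes\omega_S)\le\hom(P,A)+kc_0m$.
\end{proof}

\subsection{Unstable kernels}
We next show that a map to an admissible line bundle can be degenerate only if it kills a bounded subsheaf.

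\begin{pro}\label{pro:factor}
Let $A$ be admissible, let $P$ be bounded, and let $s:P\to A$ be nonzero.
\begin{enumerate}
\item The map $s$ factors through a nondegenerate map $Q\to A$, where $Q$ is a bounded quotient of $P$.
\item If $s$ is nondegenerate, then so is its restriction to every nonzero bounded subsheaf of $P$.
\end{enumerate}
\end{pro}
\begin{proof}
We claim that \emph{if $F=\ker s$ is not semistable, then it contains a nonzero subsheaf of slope at least $-O(1)$.}

Granting the claim, let $P_1$ be the saturation of this subsheaf in $P$. If $s|_{P_1}$ were nonzero, the subsheaf would have slope at most $O(1)-mH^2/\rk P_1$. So $s$ kills $P_1$. The quotient $P/P_1$ is bounded by Grothendieck's lemma, and (1) follows by induction on the rank. If $s$ is nondegenerate, then $F$ has no nonzero subsheaf of slope at least $-O(1)$. So (2) follows from the claim applied to the restriction.

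To prove the claim, assume that $P$ is locally free of rank $k$. The cokernel of $P^\vee\to F^\vee$ is $L\otimes(\operatorname{im}s)^{-1}$. Let $E\subset F^\vee$ be the preimage of its subsheaf $L\otimes A^{-1}$. Then $E^\vee=F$, and we have an exact sequence
$$0\lra P^\vee\lra E\lra L\otimes A^{-1}\lra0.$$
Thus $c_1(E)=mH-c_1(P)$. Since $\chi(E)=O(m)$, we have $\ch_2(E)=O(m)$, and so $-\chi(E,E)=L^2+O(m)$. By (\ref{eq:rough}), both $h^0(E)$ and $\hom(P^\vee,E)$ are $O(m)$. Restriction to $P^\vee$ is injective on endomorphisms, so $\hom(E,E)=O(m)$ as well. The inclusion $P^\vee\subset E$ determines $(C,A)$, and therefore
\begin{equation}\label{eq:deltaE}
\delta_0(E)\ge\dim|L|+\delta(A)-O(m)\ge L^2-O(m).
\end{equation}

Let $0=E_0\subset\dots\subset E_u=E$ be the HN filtration, where $u\ge2$, with factors $G_i$ of rank $r_i$. The tangent space to the stack of filtered sheaves at this point is the filtered group $\Ext^1_-(E,E)$. The groups $\Ext^p_-(E,E)$ are the abutment of a spectral sequence with terms $\Ext^p(G_j,G_i)$, $i\le j$; see \cite{DLP85} and \cite[\S2.A]{HL10}. The reduced $\Bbbk_0$-closure of the point is generically a smooth gerbe over a space of dimension $\delta_0(E)$. Hence $\delta_0(E)\le\ext^1_-(E,E)$. For $i\le j$ we have $\ext^2(G_j,G_i)=\hom(G_i,G_j\otimes\omega_S)=O(1)$ by (\ref{eq:hom}). Also $\ext^0_-(E,E)=O(m)$. Thus
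$$\delta_0(E)\le-\chi(E,E)+\sum_{i<j}\chi(G_i,G_j)+O(m).$$
Comparing with (\ref{eq:deltaE}), we obtain
\begin{equation}\label{eq:chisum}
\sum_{i<j}\chi(G_i,G_j)\ge-O(m).
\end{equation}

Write $c_1(G_i)\equiv x_iH+\nu_i$ with $\nu_i\cdot H=0$, and set
$$e_i:=\ch_2(G_i),\qquad \nu:=\Big(-\sum_i\nu_i^2\Big)^{1/2}.$$
The number $\nu$ is real by the Hodge index theorem. As $G_u$ receives a nonzero map from $P^\vee$, all $x_i$ are at least $-O(1)$. Moreover $\sum x_i=m+O(1)$, the class $\sum\nu_i$ is bounded, and $\sum e_i=O(m)$. Riemann--Roch gives
\begin{equation}\label{eq:chirr}
\sum_{i<j}\chi(G_i,G_j)=-\sum_ir_ie_i-H^2\sum_{i<j}x_ix_j-\frac{\nu^2}2+O(m+\nu).
\end{equation}

We bound the first term. Put $f_i:=\sum_{j>i}e_j$. We have $h^0(E_i)=O(m)$, and $h^2(E_i)=O(1)$ by (\ref{eq:hom}). So $\ch_2(E_i)\le O(m+\nu)$, that is, $f_i\ge-O(m+\nu)$. On the other hand, Bogomolov's inequality \cite[Theorem 3.4.1]{HL10} gives $e_j\le x_j^2H^2/(2r_j)$. Hence
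\begin{align*}
\sum_ir_ie_i=\sum_ir_i(f_{i-1}-f_i)&\ge-\frac{H^2}2\sum_{i<j}\frac{r_ix_j^2}{r_j}-O(m+\nu)\\
&\ge-\frac{H^2}2\sum_{i<j}x_ix_j-O(m+\nu).
\end{align*}
In the last step we used $x_j/r_j\le x_i/r_i$ when $x_j\ge0$; the terms with $x_j<0$ are $O(m)$. Together with (\ref{eq:chisum}) and (\ref{eq:chirr}), this yields
$$H^2\sum_{i<j}x_ix_j+\nu^2\le O(m+\nu).$$
Each product $x_ix_j$ is at least $-O(m)$. It follows first that $\nu=O(\sqrt m)$, and then that $x_1x_u\le O(m)$. Since $x_1\ge m/k-O(1)$, we get $x_u\le O(1)$. So $G_u^\vee\subset F$ has slope at least $-O(1)$, which proves the claim.
\end{proof}

\subsection{Bounds for cohomology}

\begin{lem}\label{lem:weak}
Let $A$ be admissible, and let $G$ be bounded and semistable of rank $k$. Then
$$\hom(G,A)\le k\max\{0,\,2c_0m-\eps(G,A)\}+O(1).$$
If $\eps(G,A)\le0$, then $h^0(G_C\otimes B)\le2kc_0m+O(1)$.
\end{lem}
\begin{proof}
The second statement follows from the first and (\ref{eq:rr}). After subtracting an effective divisor from $A$, it suffices to prove that $\hom(G,A)=O(1)$ when $\eps(G,A)\ge2c_0m$. Write $\cd(A)\le\sigma m$.

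Let $R$ be an integer independent of $m$, and suppose that there are $R$ independent maps $G\to A$. By Proposition \ref{pro:factor}, the map $G^{\oplus R}\to A$ factors through a nondegenerate map from a bounded quotient $Q$. In particular $R\le\hom(G,Q)$. For $m$ large in terms of $R$, inequality (\ref{eq:crude}) gives
$$\rk Q\cdot\big(c_0+\mu(Q)-\mu(G)\big)\le\sigma+1.$$
Since $\mu_{\min}(Q)\ge\mu(G)$, both $\rk Q$ and $\mu_{\max}(Q)-\mu(G)$ are at most $\sigma+1$. By (\ref{eq:hom}), $\hom(G,Q)$ is at most a constant $R_0$ which does not depend on $R$. Taking $R=R_0+1$ proves the lemma.
\end{proof}

Given $P$ and $A$, let $P^+$ be the largest term of the HN filtration of $P$ all of whose factors $G$ satisfy $\eps(G,A)>0$. We denote its rank by $k^+$; it may be zero.

\begin{pro}\label{pro:linear}
Let $A$ be admissible, let $P$ be bounded of rank $k\le n$, and let $s:P\to A$ be nondegenerate.
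\begin{enumerate}
\item We have $\dim\ker\mu_s\le cm$.
\item If $\cd(A)\ge k^+\eps(P^+,A)+\lambda$ for a real number $\lambda$, then
$$\delta(P,A,s)\le g-k\,\eps(P,A)-\lambda+cm.$$
\item We always have $\delta(P,A,s)\le g-k\,\eps(P,A)+cm$.
\end{enumerate}
\end{pro}
\begin{proof}
Lemma \ref{lem:weak}, applied to the HN factors of $P$, gives
\begin{gather*}
\hom(P^+,A)\le cm,\qquad h^0\big((P/P^+)_C\otimes B\big)\le cm,\\
\hom(P,A)\le k^+\eps(P^+,A)-k\,\eps(P,A)+cm.
\end{gather*}
If $P^+\ne0$, then $s|_{P^+}$ is nondegenerate by Proposition \ref{pro:factor}. By (\ref{eq:sard}) and the first inequality, the kernel of its Petri map has dimension at most $cm$. The second inequality now gives (1). The third gives (2), because $\delta(P,A,s)\le\delta(A)+\hom(P,A)+O(1)$. Finally, by (\ref{eq:crude}) for $s|_{P^+}$, we can always take $\lambda=-cm$, which proves (3).
\end{proof}

\section{Injectivity of the Petri map}\label{sec:petri}

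\subsection{Imposing base points}
We use the following form of the argument of \cite{FHL84}.

\begin{lem}\label{lem:fhl}
Let $Y$ be a projective variety parametrizing linear series $V\subset H^0(A)$ on $C$ with $\dim V=v$, and let $\pi:Y\to\Pic(C)$ be the induced morphism. Suppose that $\dim\pi(Y)\ge v$. Then for each $p\in C$, the locus where $V$ has a base point at $p$ has an irreducible component $Z$ with $\dim\pi(Z)\ge\dim\pi(Y)-v$.
\end{lem}
\begin{proof}
Normalize the Poincar\'e bundle to be trivial along $p$, and let $\cV$ be the tautological bundle on $Y$. The locus in question is the zero set of a section of $\cV^\vee$. The bundle $\cV$ is a subbundle of the pullback of a Picard bundle of large degree, whose dual is ample \cite{FL81}. So $\cV^\vee\langle-\epsilon\theta\rangle$ is nef for some rational $\epsilon>0$, where $\theta$ is the pullback of the theta class. Put $u=\dim\pi(Y)$, and let $\zeta$ be ample on $Y$. Chern classes of nef $\mathbb Q$-twisted bundles are nonnegative \cite[Theorem 8.2.1]{Laz04}, so
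$$c_v(\cV^\vee)\cdot\theta^{u-v}\cdot\zeta^{\dim Y-u}\ge\epsilon^v\,\theta^u\cdot\zeta^{\dim Y-u}>0.$$
The class $c_v(\cV^\vee)$ is supported on the zero set, and the lemma follows.
\end{proof}

The next proposition says that we can impose base points at a cost of $k-1$ parameters each, unless the space of maps $P\to A$ becomes very large on the way.

\begin{pro}\label{pro:degen}
Let $A$ be admissible, let $P$ be bounded and locally free of rank $k\le n$, and let $s:P\to A$ be nondegenerate. Let $\Bbbk_2\supset\Bbbk_1$ be an algebraically closed field of transcendence degree $O(m)$ over which $P$ is defined, and let $X\subset\Pic(C)$ be the $\Bbbk_2$-closure of $A$. Let $j$ and $w$ be nonnegative integers of size $O(m)$.

Then there exist $A_0\in X$, an effective divisor $D$ of degree $i\le j$, a bounded sheaf $P'$ of rank $k$, and a nondegenerate map $s':P'\to A':=A_0(-D)$, with $A'$ admissible, such that the following hold.
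\begin{enumerate}
\item $\eps(P',A')\ge\eps(P,A)+i-cm$.
\item $\delta(P',A',s',D)\ge\dim X-(k-1)i-O(1)$.
\item Either $i=j$, or $\hom(P',A')\ge w-O(1)$.
\item If $\Delta$ is a divisor defined over $\Bbbk_2$ and $H^0(\cK_s\otimes B(\Delta))\ne0$, then
$$H^0\big(\cK_{s'}\otimes B_0(\Delta+\Delta_0)\big)\ne0$$
for an effective divisor $\Delta_0$ of degree at most $cm$.
\end{enumerate}
\end{pro}
\begin{proof}
Choose a constant $\Sigma$ such that
$$g-\dim X+kj+w\le\Sigma m\qquad\text{and}\qquad|\deg A-g|\le\Sigma m.$$
Then choose an integer $a$, independent of $m$, which is large in terms of $\Sigma$ and the family containing $P$. In particular $P(a)$ is globally generated and has no higher cohomology. Put $V=H^0(P(a))$ and $v=\dim V=O(1)$. The kernel of $s$ is semistable of slope less than $-aH^2$, so $V$ injects into $H^0(A(a))$.

\medskip\noindent\emph{Step 1. A compactification.}
Consider triples $z=(A_z,V_z,\cG_z)$, where $A_z\in X$, the subspace $V_z\subset H^0(A_z(a))$ has dimension $v$, and $\cG_z\subset V_z^\vee\otimes\cO_S(aH)$ is a subsheaf with the Hilbert polynomial of $P^\vee$. They form a projective $\Bbbk_2$-scheme. Let $T$ be the $\Bbbk_2$-closure of $(A,V,P^\vee)$, and let $\pi:T\to X$ be the projection.

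Let $U\subset T\times C$ be the open set of pairs $(z,p)$ such that $(V_z^\vee\otimes\cO_S(aH))/\cG_z$ is locally free at $p$. By boundedness, there is an $e=O(1)$ such that for every $z$, the points $p$ with $(z,p)\notin U$ lie on a member of $|eH|$. In particular $U$ meets every fiber $\{z\}\times C$.

Let $\cA$, $\cV$ and $\cG$ be the universal objects. Evaluation is a section of $\cV^\vee\otimes\cA(a)$ on $T\times C$. Over $U$ it lies in the subbundle $\cG\otimes\cA$, because it does so generically. This has two consequences. First, over $U$ the condition that $p$ be a base point of $V_z$ is locally given by $k$ equations. Second, the evaluation map $V_z\otimes\cO_S(-aH)\to A_z$ factors through
$$M_z:=\operatorname{im}\big(V_z\otimes\cO_S(-aH)\to\cG_z^\vee\big).$$
Indeed, it suffices to check this at the generic point of $C$. The sheaf $M_z$ has rank $k$ and slope at most $\mu(\cG_z^\vee)=\mu(P)$, so it is bounded.

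\medskip\noindent\emph{Step 2. The base points.}
Choose $p_1,\dots,p_j\in C$ algebraically independent over $\Bbbk_2$. Starting with $Z_0=T$, use Lemma \ref{lem:fhl} to choose a component $Z_l$ of the locus in $Z_{l-1}$ where $p_l$ is a base point, with $\dim\pi(Z_l)\ge\dim\pi(Z_{l-1})-v$. We stop at the first index $i$ for which
\begin{equation}\label{eq:stop}
i=j\qquad\text{or}\qquad\dim\pi(Z_i)<\dim X-kj-w.
\end{equation}
Then $\dim\pi(Z_i)\ge g-\Sigma m-v$.

The codimension of $Z_l$ in $Z_{l-1}$ is at most $v$. It is at most $k$ unless $Z_l\times\{p_l\}$ is disjoint from $U$. Looking at one point of $Z_i$, we see that all the exceptional points $p_l$ lie on a single member of $|eH|$. They are general points of $C$ and $m>e$, so there are fewer than $h^0(\cO_S(eH))$ of them. Hence
\begin{equation}\label{eq:dimZ}
\dim Z_i\ge\dim X-ki-O(1).
\end{equation}

Let $\Bbbk_3$ be the algebraic closure of $\Bbbk_2(p_1,\dots,p_i)$, and let $z=(A_0,V_0,\cG_0)\in Z_i$ be generic over $\Bbbk_3$. Put $D=p_1+\dots+p_i$ and $A'=A_0(-D)$. Since $\delta(A')\ge\dim\pi(Z_i)$, we have $\cd(A')\le\Sigma m+v$, and $A'$ is admissible. The map $M_z\to A_0$ takes values in $A'$. By Proposition \ref{pro:factor}, it factors through a nondegenerate map $s':P'\to A'$, where $P'$ is a bounded quotient of $M_z$.

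\medskip\noindent\emph{Step 3. The rank and slope of $P'$.}
Let $k'\le k$ be the rank of $P'$, and let $\mu_1\ge\dots\ge\mu_{k'}$ be its HN slopes. They are at least $-y$, where $y:=aH^2$. Applying (\ref{eq:crude}) to the first HN subsheaf gives
$$\mu_1\le2\Sigma+c_0+1,$$
a bound which does not depend on $a$. The space $V_0$ injects into $H^0(P'(a))$. So Riemann--Roch for $P(a)$ and (\ref{eq:lps}) give
$$ky^2+ky\big(2\mu(P)-K_S\cdot H\big)+2H^2\chi(P)=2H^2v\le\sum_{l=1}^{k'}(y+\mu_l+c)^2.$$
For $a$ large, this forces $k'=k$, and then it bounds all $\mu_l$ from below independently of $a$. Expanding the squares and dividing by $y$, we conclude that
\begin{equation}\label{eq:slope}
P'=M_z\qquad\text{and}\qquad\mu(P)-c\le\mu(P')\le\mu(P).
\end{equation}
The terms involving $\Sigma$ and $\chi(P)$ have been divided by $y$, so they do not affect $c$. This proves (1).

\medskip\noindent\emph{Step 4. The remaining assertions.}
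Given $(P',A',s',D)$, the point $z$ depends on $O(1)$ further parameters, namely the choices of $V_0\subset H^0(P'(a))$ and of $\cG_0$. The pair $(z,D)$ has transcendence degree $i+\dim Z_i$ over $\Bbbk_2$. So (2) follows from (\ref{eq:dimZ}).

For the same reason, $z$ has transcendence degree at most $\hom(P',A')+O(1)$ over $\Bbbk_3(A_0)$. This transcendence degree equals $\dim Z_i-\dim\pi(Z_i)$. If $i<j$, it is at least $w-O(1)$ by (\ref{eq:stop}) and (\ref{eq:dimZ}). This proves (3).

For (4), view a nonzero section of $\cK_s\otimes B(\Delta)$ as a map $t:P^\vee\to B(\Delta)$ which kills the evaluation section. The spaces of lines in $\Hom(\cG_z,B_z(\Delta))$ form a projective scheme over $T$, in which the $\Bbbk_2$-closure of $[t]$ surjects onto $T$. We thus obtain a nonzero map $t_0:\cG_0\to B_0(\Delta)$ which kills the evaluation section over $U$. It is a rational section of $\cK_{s'}\otimes B_0(\Delta)$. As a section of $\cG_0^\vee|_C\otimes B_0(\Delta)$ it has $O(1)$ poles, by Remark \ref{rem:free}. By (\ref{eq:slope}), the subsheaf $P'_C\subset\cG_0^\vee|_C$ has colength at most $cm$, and (4) follows.
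\end{proof}

\subsection{Independence of two Brill--Noether conditions}
We must still deal with the second alternative in Proposition \ref{pro:degen} (3). The tool is the following result: the cost of an unexpected section of a twist of $B$ adds to the cost of a nondegenerate map to $A$.

\begin{pro}\label{pro:mixed}
Let $A$ be admissible, and let $\Delta$ be an effective divisor of degree $O(m)$. Let $G$ be bounded and semistable of rank at most $n$, with $H^0(G_C\otimes B(\Delta))\ne0$. Let $P$ be bounded of rank $k\le n$. Suppose that either $P=0$ or there is a nondegenerate map $s:P\to A$. Then
$$\cd(A)\ge k\,\eps(P,A)-\eps(G,A)-c(m+\deg\Delta).$$
\end{pro}
\begin{proof}
Put $\beta=-\eps(G,A)$ and $m'=m+\deg\Delta$. If $\beta\le0$, the statement follows from (\ref{eq:crude}). Assume $\beta>0$, and argue by induction on $k$.

Suppose $k=0$. The section gives a nonzero map $G^\vee\to B(\Delta)$. It factors through a nondegenerate map from a bounded quotient $Q$ of $G^\vee$. By semistability, $\eps(Q,B(\Delta))\ge\beta-\deg\Delta$. So $\cd(B(\Delta))\ge\beta-cm'$ by (\ref{eq:crude}), and hence $\cd(A)\ge\beta-cm'$.

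Suppose $k\ge1$. By Remark \ref{rem:free}, after enlarging $\Delta$ by $O(1)$ points, we may assume that $P$ is locally free. Choose $\Bbbk_2$ of minimal transcendence degree such that $P$, $G$ and $\Delta$ are defined over it. Apply Proposition \ref{pro:degen} with
$$j=\lfloor\beta\rfloor,\qquad w=(2nc_0+1)m.$$
Here $\dim X\ge\delta(A)-cm'$. By semicontinuity, there is a nonzero section of $G_C\otimes B_0(\Delta)$. It gives a nonzero section $t'$ of $G_C\otimes B'(\Delta)$ vanishing on $D$, since $B'=B_0(D)$.

We have $\eps(G,A')=-(\beta-i)\le0$, so $h^0(G_C\otimes B'(\Delta))\le cm'$ by Lemma \ref{lem:weak}. The section $t'$ determines $D$ up to finitely many choices. Hence forgetting $D$ loses at most $cm'$ parameters, and
\begin{equation}\label{eq:mixedlow}
\delta(P',A',s')\ge\delta(A)-(k-1)i-cm'.
\end{equation}

We claim that
\begin{equation}\label{eq:mixedup}
\delta(P',A',s')\le g-k\,\eps(P',A')-(\beta-i)+cm'.
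\end{equation}
If $i=j$, this is Proposition \ref{pro:linear} (3). Otherwise $\hom(P',A')\ge w-O(1)$, and Lemma \ref{lem:weak} shows that $(P')^+\ne P'$. So the induction hypothesis applies to $A'$, $G$ and the restriction of $s'$ to $(P')^+$. It allows us to take $\lambda=\beta-i-cm'$ in Proposition \ref{pro:linear} (2), which proves the claim.

Combining (\ref{eq:mixedlow}), (\ref{eq:mixedup}) and Proposition \ref{pro:degen} (1), we find that the terms in $i$ cancel. What remains is $\delta(A)\le g-k\,\eps(P,A)-\beta+cm'$.
\end{proof}

\subsection{Vanishing of relations}
For the sake of the induction, we allow relations with poles.

\begin{thm}\label{thm:petri}
Let $A$ be admissible, let $P$ be bounded, and let $s:P\to A$ be nondegenerate. Then
$$H^0\big(\cK_s\otimes B(\Delta)\big)=0$$
for every effective divisor $\Delta$ of degree $O(m)$. In particular, $\mu_s$ is injective.
\end{thm}
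\begin{proof}
We use induction on $k=\rk P$, and take $n=k$. If $k=1$, then $\cK_s=0$. Let $k\ge2$, and suppose that the group is nonzero. As before, we may assume that $P$ is locally free. Choose a constant $\sigma\ge1$ such that $\cd(A)$, $\deg\Delta$ and $|\eps(P,A)|$ are at most $\sigma m$.

Let $J$ be any positive integer independent of $m$. We shall show that $J\le c\sigma$. Since $c$ does not depend on $J$, this is a contradiction.

Choose $\Bbbk_2$ of minimal transcendence degree such that $P$ and $\Delta$ are defined over it. Apply Proposition \ref{pro:degen} with
$$j=Jm,\qquad w=k(2c_0+J+1)m.$$
Then $\dim X\ge g-c\sigma m$ and $\eps(P',A')\ge i-c\sigma m$. By part (4), there are an effective divisor $\Delta'$ of degree at most $c\sigma m$ and a nonzero section
$$t'\in H^0\big(\cK_{s'}\otimes B_0(\Delta')\big)\subset H^0\big(\cK_{s'}\otimes B'(\Delta')\big).$$
The larger space has dimension at most $c\sigma m$ by Proposition \ref{pro:linear} (1). As an element of this space, $t'$ vanishes on $D$, so it determines $D$ up to finitely many choices. Hence Proposition \ref{pro:degen} (2) gives
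\begin{equation}\label{eq:finallow}
\delta(P',A',s')\ge g-(k-1)i-c\sigma m.
\end{equation}

Suppose first that $i=j$. Proposition \ref{pro:linear} (3) gives $\delta(P',A',s')\le g-kj+c\sigma m$. Comparing with (\ref{eq:finallow}), we get $Jm=j\le c\sigma m$.

Suppose next that $i<j$, so that $\hom(P',A')\ge w-O(1)$. By Lemma \ref{lem:weak}, the last HN factor $G$ of $P'$ satisfies $\eps(G,A')\le-Jm$. The image of $t'$ in $H^0(G_C\otimes B'(\Delta'))$ is nonzero. Otherwise $t'$ would be a relation, with $O(m)$ poles, for the restriction of $s'$ to $\ker(P'\to G)$. This restriction is nondegenerate and has smaller rank, so the induction hypothesis excludes such a relation.

We can therefore apply Proposition \ref{pro:mixed} to $A'$, $G$ and $(P')^+$. It allows us to take $\lambda=Jm-c\sigma m$ in Proposition \ref{pro:linear} (2), so
$$\delta(P',A',s')\le g-ki-Jm+c\sigma m.$$
Comparing with (\ref{eq:finallow}), we get $i+Jm\le c\sigma m$. This completes the proof.
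\end{proof}

\begin{cor}\label{cor:codim}
If $A$ is admissible, $P$ is bounded of rank $k$, and $s:P\to A$ is nondegenerate, then
$$\cd(A)\ge k(g-\deg A)+m\,c_1(P)\cdot H-O(1).$$
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:petri} with Lemma \ref{lem:conormal} and (\ref{eq:rr}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt:petri}]
A very general curve is generic over $\Bbbk_0$, and a very general point $A$ of the given subvariety has $\cd(A)\le\sigma m$. If the evaluation map $V\otimes\cO_S\to A$ is nondegenerate, we apply Theorem \ref{thm:petri}. Otherwise it kills a nonzero bounded subsheaf $P_1$, by Proposition \ref{pro:factor}. For a suitable $e$ independent of $m$, the sheaf $P_1(e)$ has a nonzero section, and this is the required relation.
\end{proof}

\section{Dimensions of Brill--Noether loci}\label{sec:dim}

For fixed $m$, the assertions of Theorems \ref{mt:exact} and \ref{mt:formula} are constructible conditions on smooth curves in $|mH|$. So it suffices to prove them for our generic curve $C$.

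\subsection{The dimension formula}

\begin{lem}\label{lem:ell}
Let $A\in\Pic^d(C)$ be admissible, and let $V\subset H^0(A)$ have dimension $r+1$. Then there is an $\ell\in\{0,\dots,r\}$ such that
$$\delta(A)\le\rho(g,r-\ell,d)-\gamma_\ell m+O(1).$$
We can take $\ell\ge1$ unless the evaluation map $V\otimes\cO_S\to A$ is nondegenerate.
\end{lem}
\begin{proof}
By Proposition \ref{pro:factor}, the evaluation map factors through a nondegenerate map $Q\to A$, where $Q$ is a bounded quotient of $V\otimes\cO_S$. Write its rank as $k=r+1-\ell$. If $\ell=0$, then $Q=V\otimes\cO_S$.

The space $V$ injects into $H^0(Q)$ and generates $Q$. Hence $k-1$ general elements of $V$ span a subbundle of $Q$ outside a finite set. A section of $Q$ whose wedge product with them vanishes is a linear combination of them. The coefficients are regular outside a finite set, hence constant. Thus $h^0(\det Q)\ge(r+1)-(k-1)=\ell+1$, and so $c_1(Q)\cdot H\ge\gamma_\ell$. The lemma now follows from Corollary \ref{cor:codim}.
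\end{proof}

\begin{proof}[Proof of Theorem \ref{mt:formula}]
Put $d_1=g-\gamma_rm$, and suppose first that $d_1\le d\le g+r$. Then $W^r_d(C)$ is nonempty, and each of its components has dimension at least $\rho(g,r,d)=g-O(m)$ \cite[Chapters IV and V]{ACGH85}. So the $\Bbbk_1$-generic points of the components are admissible, and Lemma \ref{lem:ell} gives the upper bound.

For the lower bound, choose $N_\ell\in\Pic(S)$ with $N_\ell\cdot H=\gamma_\ell$ and $h^0(N_\ell)\ge\ell+1$. For large $m$ we have $H^0(N_\ell)=H^0(N_\ell|_C)$. The term $\ell=0$ has been accounted for, so fix $\ell\ge1$ and put $e=d-\gamma_\ell m<g$. On the symmetric product $C^{(e)}$, the cohomology of the line bundles $N_\ell|_C(D)$ is computed by a two-term complex of vector bundles. Choosing $\ell+1$ sections of $N_\ell$ gives a subbundle of rank $\ell+1$ in its kernel. Dividing by this subbundle, we see that
$$Y=\{D\in C^{(e)}\ |\ h^0(N_\ell|_C(D))\ge r+1\}$$
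is a degeneracy locus whose components have codimension at most $(r-\ell)(g-d+r)$. It contains the sum $D_0$ of a member of $|N_r|_C|$ and a general effective divisor of degree $e-\gamma_rm$. As $e<g$, we have $h^0(D_0)=h^0(N_r)=O(1)$. So the fiber of $Y\to W^r_d(C)$ through $D_0$ has dimension $O(1)$, and
\begin{align*}
\dim W^r_d(C)&\ge e-(r-\ell)(g-d+r)-O(1)\\
&\ge\rho(g,r-\ell,d)-\gamma_\ell m-O(1).
\end{align*}

Now suppose $d\le d_1$. The maximum in the theorem is then attained at $\ell=r$, and equals $d-\gamma_rm$. Adding all effective divisors of degree $d_1-d$ to a subvariety of $\Pic^d(C)$ raises its dimension by $d_1-d$, unless the result is the whole Picard variety. So if $W^r_d(C)$ is nonempty, then
$$\dim W^r_d(C)\le\dim W^r_{d_1}(C)-(d_1-d)\le d-\gamma_rm+O(1).$$
This gives the upper bound and the emptiness statement. For $d\ge\gamma_rm$, the lower bound is obtained by adding effective divisors to $N_r|_C$.
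\end{proof}

\subsection{The range of the Brill--Noether theorem}

\begin{proof}[Proof of Theorem \ref{mt:exact}]
For $1\le\ell\le r$ we have
\begin{equation}\label{eq:diff}
\rho(g,r-\ell,d)-\gamma_\ell m=\rho(g,r,d)+\ell\Big(g-d-\frac{\gamma_\ell}{\ell}\,m\Big)+O(1).
\end{equation}
Part (2) follows from this and Theorem \ref{mt:formula}.

For (1), put $h=g-d+r$ and $\rho=g-(r+1)h$. We may assume $h\ge1$. Every component of $W^r_d(C)$ has dimension at least $\rho$. Let $A\in W^r_d(C)$ be any point with $\delta(A)\ge\rho-1$. It is admissible, with constants independent of $b$, because $h\le\tau_rm+r$. Choose $V\subset H^0(A)$ of dimension $r+1$.

If $b$ is large, Lemma \ref{lem:ell} and (\ref{eq:diff}) show that $V\otimes\cO_S\to A$ is nondegenerate. Its Petri map is then injective by Theorem \ref{thm:petri}. Lemma \ref{lem:conormal}, which has no error term in this case, gives
$$(r+1)h\le(r+1)\,h^1(A)\le\cd(A)\le(r+1)h+1.$$
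Hence $\delta(A)\le\rho$ and $h^1(A)=h$. So $V=H^0(A)$, and $W^r_d(C)$ is smooth at $A$ by \cite[Proposition IV.4.2]{ACGH85}.

The components of $W^r_d(C)$ and of its singular locus are defined over $\Bbbk_1$. Therefore $W^r_d(C)$ has pure dimension $\rho$ and is regular in codimension one. Being determinantal of the expected dimension, it is Cohen--Macaulay, hence normal. It is connected by \cite{FL81}, since $\rho>0$. Thus it is irreducible.
\end{proof}

\subsection{An example and a further question}

\begin{exmp}
Let $S\subset\bP^N$ be a nondegenerate smooth surface whose Picard group is generated by the hyperplane class $H$, for instance a very general surface of degree at least $4$ in $\bP^3$. Then $\gamma_\ell=H^2$ for $1\le\ell\le N$. Let $C$ be a general section of $S$ by a hypersurface of degree $m\gg0$, and let $1\le r\le N$. For $\deg C\le d\le g+r$ we obtain
$$\dim W^r_d(C)=\max\{\rho(g,r,d),\ d-\deg C\}+O(1).$$
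Moreover, $W^r_d(C)$ is irreducible and normal of dimension $\rho(g,r,d)$ whenever $g-d\le(\deg C)/r-b$.
\end{exmp}

Our arguments keep $r$ fixed and do not give explicit values of $b$ and $m_0$. In particular, beyond the threshold they leave the constant term in Theorem \ref{mt:formula} undetermined.

\begin{question}
Can this constant term be expressed through the families of line bundles on $S$ which compute the numbers $\gamma_\ell$?
\end{question}

\begin{thebibliography}{ACGH85}

\bibitem[AF11]{AF11} M. Aprodu and G. Farkas, \emph{Green's conjecture for curves on arbitrary K3 surfaces}, Compos. Math. 147 (2011), 839--851.

\bibitem[ACGH85]{ACGH85} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem[Bay18]{Bay18} A. Bayer, \emph{Wall-crossing implies Brill--Noether: applications of stability conditions on surfaces}, Proc. Sympos. Pure Math. 97.1 (2018), 3--27.

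\bibitem[BL17]{BL17} A. Bayer and C. Li, \emph{Brill--Noether theory for curves on generic abelian surfaces}, Pure Appl. Math. Q. 13 (2017), 49--76.

\bibitem[DLP85]{DLP85} J.-M. Dr\'ezet and J. Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\bP_2$}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 193--243.

\bibitem[FHL84]{FHL84} W. Fulton, J. Harris and R. Lazarsfeld, \emph{Excess linear series on an algebraic curve}, Proc. Amer. Math. Soc. 92 (1984), 320--322.

\bibitem[FL81]{FL81} W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981), 271--283.

\bibitem[GK26]{GK26} S. Geiger and A. Kretschmer, \emph{On the Brill--Noether theory of sheaves on regular surfaces}, arXiv:2609.06824.

\bibitem[Gie82]{Gie82} D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982), 251--275.

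\bibitem[GL96]{GL96} D. Gieseker and J. Li, \emph{Moduli of high rank vector bundles over surfaces}, J. Amer. Math. Soc. 9 (1996), 107--151.

\bibitem[GH80]{GH80} P. Griffiths and J. Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. 47 (1980), 233--272.

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[JR21]{JR21} D. Jensen and D. Ranganathan, \emph{Brill--Noether theory for curves of a fixed gonality}, Forum Math. Pi 9 (2021), e1.

\bibitem[KLM19]{KLM19} A. L. Knutsen, M. Lelli-Chiesa and G. Mongardi, \emph{Severi varieties and Brill--Noether theory of curves on abelian surfaces}, J. Reine Angew. Math. 749 (2019), 161--200.

\bibitem[LV24]{LV24} H. Larson and S. Vemulapalli, \emph{Brill--Noether theory of smooth curves in the plane and on Hirzebruch surfaces}, arXiv:2408.12678.

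\bibitem[Laz86]{Laz86} R. Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986), 299--307.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LC13]{LC13} M. Lelli-Chiesa, \emph{Green's conjecture for curves on rational surfaces with an anticanonical pencil}, Math. Z. 275 (2013), 899--910.

\bibitem[O'G96]{OG96} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996), 141--207.

\bibitem[Pao95]{Pao95} R. Paoletti, \emph{Free pencils on divisors}, Math. Ann. 303 (1995), 109--123.

\bibitem[Par95]{Par95} G. Pareschi, \emph{A proof of Lazarsfeld's theorem on curves on K3 surfaces}, J. Algebraic Geom. 4 (1995), 195--200.

\bibitem[Pfl17]{Pfl17} N. Pflueger, \emph{Brill--Noether varieties of $k$-gonal curves}, Adv. Math. 312 (2017), 46--63.

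\bibitem[Ser87]{Ser87} F. Serrano, \emph{Extension of morphisms defined on a divisor}, Math. Ann. 277 (1987), 395--413.

\end{thebibliography}
\end{document}
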